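# Splendid equivalences are exactly the derived equivalences that lift to the sphere spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a derived equivalence between blocks of finite groups lifts to the $p$-complete sphere spectrum if and only if it is splendid. Hence the linear form of the spectral Broué problem of Feng, Treumann and Yuan is equivalent, block by block, to Rickard's form of Broué's conjecture. We also show that splendid equivalences induce equivalences between blocks of all $p$-local Mackey functors, not only cohomological ones. The main tool is a detection theorem: a Borel action on a finite $p$-complete spectrum is built from finitely many orbits, up to retracts, if its restriction to every cyclic $p$-subgroup is.

## 1. Introduction

Let $k$ be a perfect field of characteristic $p$, let $W=W(k)$, and let $\mathcal O$ be $k$ or $W$. Let $\mathbb S$ be the spherical Witt vectors of $k$, the $p$-complete $E_\infty$-ring with $\pi_*\mathbb S=W\otimes\pi_*^s$. For $k=\mathbb F_p$ this is the $p$-complete sphere. For a finite group $G$, the blocks of $kG$, $WG$ and $\mathbb S[G]$ correspond. All spectral bimodules and Morita equivalences below are $\mathbb S$-linear.

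Let $b$ and $c$ be blocks of $G$ and $H$. A subgroup of $G\times H$ is *twisted diagonal* if it meets both factors trivially. A *splendid Rickard complex* is a bounded complex $\bar X$ of $p$-permutation $(\mathcal OGb,\mathcal OHc)$-bimodules with twisted diagonal vertices, admitting homotopy equivalences $\bar X\otimes_H\bar X^*\simeq\mathcal OGb$ and $\bar X^*\otimes_G\bar X\simeq\mathcal OHc$. Rickard's form of Broué's conjecture [Ri] predicts such a complex between a block with abelian defect group and its Brauer correspondent.

### Previous results

Rognerud [R2] proved that splendid equivalences induce equivalences between blocks of *cohomological* Mackey functors, and Linckelmann [L1] gave a proof through source algebras. Linckelmann asked whether source algebras also describe the blocks of arbitrary Mackey functors [L1, Remark 1.7]. Bouc asked whether Broué's conjecture holds for blocks of $p$-local Mackey algebras [R1, Question 1.1]. Rognerud proved this for blocks of defect one and for principal blocks of $p$-nilpotent groups [R1].

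Feng, Treumann and Yuan [FTY] asked whether Broué's conjecture holds over $\mathbb S$. They proved it for cyclic defect groups by lifting Rouquier's two-term complex, and left open whether the other known equivalences lift. They also note that it is unknown whether the category of finite $p$-complete spectra with $G$-action is finitely generated.

### New results

For a finite group $\Gamma$, put $\mathcal B(\Gamma)=\operatorname{Fun}(B\Gamma,\operatorname{Perf}\mathbb S)$. Let $\mathcal P(\Gamma)$ be the thick subcategory generated by the objects $\mathbb S[\Gamma/Q]$, for $p$-subgroups $Q$.

**Theorem A.** *For a two-sided tilting complex $\bar X$ of $(\mathcal OGb,\mathcal OHc)$-bimodules, the following are equivalent.*

1. *$\bar X\simeq\mathcal O\otimes_{\mathbb S}M$ for an invertible $(\mathbb S[G]b,\mathbb S[H]c)$-bimodule $M$.*
2. *There is such an $M$ in $\mathcal P(G\times H)$.*
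3. *$\bar X$ is isomorphic in the derived category to a splendid Rickard complex.*

*In particular, $\mathbb S[G]b$ and $\mathbb S[H]c$ are Morita equivalent if and only if $b$ and $c$ are splendidly Rickard equivalent.*

There is no hypothesis on the defect groups. Condition 1 makes no reference to subgroups or permutation modules, so it characterises splendid equivalences ring-theoretically.

**Theorem B.** *An object of $\mathcal B(\Gamma)$ lies in $\mathcal P(\Gamma)$ if and only if its restriction to every cyclic $p$-subgroup $C$ lies in $\mathcal P(C)$. If $p$ divides $|\Gamma|$, no countable set of objects generates $\mathcal B(\Gamma)$ as a thick subcategory.*

**Theorem C.** *A splendid Rickard equivalence between $b$ and $c$ induces a derived equivalence between the corresponding blocks of the $p$-local Mackey algebras, over $k$, over $W$, and over any commutative $W$-algebra. A splendid Morita equivalence induces a Morita equivalence. In particular, the source algebra of a block determines its category of Mackey functors.*

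Thus the questions of Bouc and of Feng–Treumann–Yuan have positive answers whenever Rickard's conjecture holds. For $k$ large enough, this includes all blocks of symmetric groups with abelian defect groups [CR] and all principal blocks with defect group $C_3\times C_3$ [KK]. Conversely, the $\mathbb S$-linear spectral statement for a block implies Rickard's conjecture for it. We do not prove that conjecture itself.

For algebraically closed $k$, Theorem A and [BP] show that the Morita class of $\mathbb S[G]b$ determines the defect group, the fusion system and the isotypy class of $b$. It is a strictly finer invariant than the derived category of $kGb$. Indeed, Huang's block of $SU_3(2)$ [Hu] is Morita equivalent to $kQ_8$ but not splendidly Rickard equivalent to it, so its spherical form is not Morita equivalent to $\mathbb S[Q_8]$.

Section 3 proves $3\Rightarrow2$ by obstruction theory. The implication $1\Rightarrow3$ is harder, because an invertible bimodule need not lie in $\mathcal P$. We measure the failure by exponents in $\mathbb Z_p/\mathbb Z$ attached to cyclic subgroups. We then cancel these exponents by an autoequivalence which is trivial over $W$.

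## 2. Preliminaries

Unadorned tensor products and duals $Y^\vee$ of spectra are over $\mathbb S$. The categories $\mathcal P$ are preserved by tensor products, duals, restriction and induction. By transfer, membership of $\mathcal P(\Gamma)$ can be tested on a Sylow $p$-subgroup. Call $Y$ *$K$-perfect* if it is perfect over $\mathbb S[K]$. In that case $Y_{hK}\simeq Y^{hK}$.

**Reduction modulo $p$.** Let $T$ be a bounded below $\mathbb S$-module with finitely generated homotopy groups. Then $k\otimes T=0$ implies $T=0$, and
$$T\simeq\lim_m T\otimes\mathbb S_m,\qquad \mathbb S_m=(\tau_{\le m}\mathbb S)/p^m.\tag{1}$$
Each $\mathbb S_m$ is a finite extension of shifts of $k$.

By minimal resolutions, $Y\in\mathcal B(K)$ is $K$-perfect exactly when $k\otimes Y$ is perfect over $kK$. Consequently $M\in\mathcal B(G\times H)$ is an invertible bimodule for $b,c$ exactly when $k\otimes M$ is a two-sided tilting complex. To see this, test the action map $\mathbb S[G]b\to(M\otimes M^\vee)^{hH}$ and its analogue for $H$ modulo $p$. The inverse of $M$ is $M^\vee$. Every invertible bimodule is perfect on each side, and so lies in $\mathcal B(G\times H)$.

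**The Segal conjecture.** Let $Q$ be a $p$-group. Carlsson's theorem [Ca] says that the unit of the category of $\mathbb S$-modules in genuine $Q$-spectra is Borel complete. The case of general $k$ follows from that of $\mathbb F_p$, since $\mathbb S$ is a retract of a product of $p$-complete spheres. The compact objects of this category are therefore Borel complete, and they form a category equivalent to $\mathcal P(Q)$.

Write $\underline Y$ for the Borel complete genuine object associated with $Y$. Let $V_Q$ be the sum of one complex character with kernel $D$ for each maximal subgroup $D<Q$. Put
$$Y^{\tau Q}=\Phi^Q\underline Y=\operatorname{colim}_n\,(Y\otimes S^{nV_Q})^{hQ}.$$
For $|Q|=p$ this is the Tate construction $Y^{tQ}$. We use two standard consequences of Carlsson's theorem.

* For finite $\Gamma$-sets $\Omega,\Omega'$ with $p$-group stabilisers, $\operatorname{map}_\Gamma(\mathbb S[\Omega],\mathbb S[\Omega'])$ is connective of finite type. Its $\pi_0$ is $W$ tensored with the Burnside group of spans from $\Omega$ to $\Omega'$.
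* We have $\mathbb S[\Omega]^{\tau Q}=\mathbb S[\Omega^Q]$. The map $\pi_0\mathbb S[\Omega]^{hQ}\to W[\Omega^Q]$ kills proper transfers and preserves fixed points, so it lifts the Brauer homomorphism.

**Lemma 2.1.** *An object $Y\in\mathcal B(Q)$ lies in $\mathcal P(Q)$ if and only if $Y^{\tau D}\otimes(Y^\vee)^{\tau D}\to(Y\otimes Y^\vee)^{\tau D}$ is an equivalence for all $D\le Q$.*

*Proof.* Since the unit is Borel complete, $\underline{Y^\vee}$ is the functional dual of $\underline Y$. Also $\underline{Y\otimes Y^\vee}$ is its internal endomorphism object. The condition thus says that $\underline Y$ is dualisable, or equivalently compact. ∎

**Spheres of $p$-adic representations.** The abelian group $[BQ,BSL_1(S^\wedge_p)]$ is pro-$p$. So the homomorphism $V\mapsto S^{V-2\dim V}$ on the complex representation ring extends $\mathbb Z_p$-linearly. We obtain invertible objects
$$L^\alpha\in\mathcal B(Q),\qquad\alpha\in RU(Q)\otimes\mathbb Z_p.$$
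They are compatible with pullback along homomorphisms, and $W\otimes L^\alpha$ is the trivial module $W$.

## 3. Lifting splendid complexes

Let $\mathcal H(G,H)$ consist of the retracts of finite sums of objects $\mathbb S[(G\times H)/Q]$, with $Q$ a twisted diagonal $p$-subgroup. These categories are closed under duals and relative tensor products, and $\mathbb S[H]\in\mathcal H(H,H)$.

The endomorphism ring spectrum $\mathcal E$ of the sum of these orbits is connective. The thick closure of $\mathcal H=\mathcal H(G,H)$ is $\operatorname{Perf}\mathcal E$. Base change to $\pi_0\mathcal E$ gives the weight complex functor
$$\omega:\operatorname{Perf}\mathcal E\longrightarrow K^b(h\mathcal H).$$
Exact functors out of $\operatorname{Perf}\mathcal E$ are determined by their restrictions to $\mathcal H$, and likewise in several variables [So, Ao]. Hence $\omega$ commutes with duals and relative tensor products, and the complex $\mathcal O\otimes\omega(X)$ represents $\mathcal O\otimes X$.

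Consider the functor $\mathcal O\otimes-$ from $h\mathcal H$ to $p$-permutation bimodules with twisted diagonal vertices. It is full, since spans realise all double coset maps. It reflects isomorphisms, so its kernel $J$ lies in the radical. As $\pi_0\mathcal E$ is a finite $W$-algebra, it is $J$-adically complete and idempotents lift. So the functor is essentially surjective.

**Proposition 3.1.** *Every splendid Rickard complex $\bar X$ has the form $\mathcal O\otimes\omega(X)$ for some $X\in\operatorname{Perf}\mathcal E$.*

*Proof.* We extend Rickard's argument for lifting from $k$ to $W$ [Ri, §5]. For $U,U'\in\mathcal H(G,H)$, adjunction gives a natural equivalence
$$\operatorname{map}_{G\times H}(U,U')\simeq\operatorname{map}_{H\times H}(\mathbb S[H],U^\vee\otimes_GU').\tag{2}$$
On $\pi_0$ it identifies the ideals $J^n$ on the two sides. Indeed, each direction consists of tensoring with a fixed object and composing with a unit or counit, and these operations preserve $J^n$.

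*Lifting to $h\mathcal H$.* By (2), the total complex $(J^n/J^{n+1})(\bar X,\bar X)$ is isomorphic to $(J^n/J^{n+1})(\mathcal OH,\bar X^*\otimes_G\bar X)$. Since $\bar X^*\otimes_G\bar X$ is homotopy equivalent to $\mathcal OHc$, its cohomology is concentrated in degree zero.

Lift the terms of $\bar X$, and lift its differential to a map $d$. If $d^2\in J^n$, its class modulo $J^{n+1}$ is a 2-cocycle. Hence $d^2\equiv dh+hd$ for some $h\in J^n$, and then $(d-h)^2\in J^{n+1}$. In the limit we obtain a complex $X_0$ in $h\mathcal H$ lifting $\bar X$.

*Lifting to $\mathcal E$.* Reduction takes minimal complexes in the Krull–Schmidt category $h\mathcal H(H,H)$ to minimal complexes, and it kills no nonzero object. So $X_0^\vee\otimes_GX_0$ is homotopy equivalent to a complex concentrated in degree zero. Applying $\pi_m$ to (2) gives
$$\operatorname{Ext}^j_{\pi_0\mathcal E}(X_0,\;X_0\otimes_{\pi_0\mathcal E}\pi_m\mathcal E)=0\qquad(j\ne0).$$
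The map $\tau_{\le m}\mathcal E\to\tau_{\le m-1}\mathcal E$ is a square-zero extension by $\Sigma^m\pi_m\mathcal E$. The obstruction to extending a lift of $X_0$ across it lies in this group with $j=m+2$ [Lu]. Thus there are compatible lifts to all $\tau_{\le m}\mathcal E$. Their limit is a bounded below $\mathcal E$-module whose base change to $\pi_0\mathcal E$ is $X_0$. It is therefore perfect. ∎

The lift $X$ is invertible by Section 2. This proves $3\Rightarrow2$ in Theorem A, and $2\Rightarrow1$ is trivial.

**Proof of Theorem C.** The Mackey functors represented by $G/Q$, for $p$-subgroups $Q$, are projective generators of the category of $p$-local Mackey functors. An indecomposable projective belongs to the block corresponding to $b$ exactly when its value at the trivial subgroup belongs to $b$ [TW, §§12, 17; R1, §3]. By the Segal conjecture, the finitely generated projectives of this block over $W$ therefore form the $b$-part $h\mathcal H(G,1)_b$ of $h\mathcal H(G,1)$.

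Let $X$ be as in Proposition 3.1 and put $X_0=\omega(X)$. Applying $\omega$ gives homotopy equivalences $X_0\otimes_HX_0^\vee\simeq\mathbb S[G]b$ and $X_0^\vee\otimes_GX_0\simeq\mathbb S[H]c$. Hence
$$X_0\otimes_H-:K^b(h\mathcal H(H,1)_c)\longrightarrow K^b(h\mathcal H(G,1)_b)$$
is an equivalence. It remains one after extending scalars and splitting idempotents. By Rickard's Morita theorem, the blocks are derived equivalent.

If $\bar X$ is concentrated in degree zero, so is $X_0$, and the categories of projectives are themselves equivalent. An isomorphism of source algebras gives such an $\bar X$. ∎

## 4. Modules over the Steenrod algebra

Let $E$ be elementary abelian of rank $r$, let $\mathbb H=H^*(BE;k)$, and let $\mathcal A$ be the Steenrod algebra tensored with $k$. Choose a basis $y_1,\dots,y_r$ of $H^1(E;\mathbb F_p)$. Put $x_j=\beta y_j$ and $R=k[x_1,\dots,x_r]$.

A *rational form* is a nonzero $\mathbb F_p$-combination $\ell$ of the $x_j$. The quotient $R/\ell$ is the polynomial ring belonging to a maximal subgroup $E'$. Set
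$$\delta=\det(x_j^{p^i})_{0\le i<r,\;1\le j\le r},\qquad R_\delta=R[\delta^{-1}].$$
Up to a scalar, $\delta$ is the product of one rational form from each line, that is, the Euler class of $V_E$.

An *$R\mathcal A$-module* is a finitely generated graded $R$-module with an $\mathcal A$-action satisfying the Cartan formula. We use the same convention over $\mathbb H$, $R_\delta$ and $\mathbb H_\delta$. An $R\mathcal A$-module is *unipotent* if it has a finite filtration whose factors are subquotients of shifts of $R$. We record three facts.

**(U1)** Unipotent modules are closed under subquotients and extensions. The cohomology of any subgroup of $E$ is unipotent: filter it by the number of $y$'s.

**(U2)** A unipotent module killed by $\ell$ is unipotent for $E'$. Indeed, by Artin–Rees, a subquotient of $R$ killed by $\ell$ is a subquotient of some $R/\ell^n$, which is filtered by shifts of $R/\ell$.

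**(U3)** If every $N/\ell N$ is unipotent, so is every $\delta$-torsion subquotient of $N$. By Artin–Rees it suffices to treat $N/\delta^nN$. This is filtered by quotients of modules $sR\otimes_RN/\ell N$, with $s$ a product of rational forms, and these are unipotent.

### Differential operators

Let $\mathcal D$ be the ring of differential operators on $R_\delta$, with $R_\delta$-basis the divided derivatives $\partial^{[I]}$. Let $\epsilon$ denote a set of formal variables. For $x'\in R_\delta[[\epsilon]]^r$ congruent to $x$ modulo $\epsilon$, put
$$T_{x'}=\sum_I(x'-x)^I\partial^{[I]},\qquad\text{so that }T_{x'}s=s(x').$$
For $f(z)=z+\sum_{i\ge1}f_iz^{p^i}$ with $f_i\in(\epsilon)$, put $P_f=\sum_If^IP^I$. Here the $P^I$ are the Milnor basis elements, with $P^I=Sq(2I)$ if $p=2$. On $R_\delta$ we have $P_f=T_{f(x)}$, and the other Milnor basis elements act as zero.

Every $x'$ equals $f(x)$ for some $f$, because $\det(x_j^{p^i})_{1\le i,j\le r}=\delta^p$. So the action on $R_\delta$ defines a surjection from the smash product $R_\delta\#\mathcal A$ onto $\mathcal D$.

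For $w\in\mathbb Z_p$, let $\delta^wR_\delta$ be the free module on a generator $\delta^w$ of degree zero, with
$$T_{x'}\delta^w=(\delta(x')/\delta(x))^w\delta^w.$$

**Lemma 4.1.** *Let $r\ge1$. Every $R_\delta\mathcal A$-module is torsion-free, and hence of finite length. If $N$ is simple, the action factors through $\mathcal D$. After a shift, $N$ is then evenly graded, and there is $w\in\mathbb Z_p$ such that*
$$T_{ux'}v=u^{w+d}\,T_{x'}v\qquad(v\in N^{2d},\ u\in1+(\epsilon)).\tag{3}$$
*If $r=1$, then $N$ is a shift of $\delta^wR_\delta$.*

*Proof.* Each finite Hopf subalgebra $\mathcal A'\subset\mathcal A$ commutes with the $p^e$-th powers in $R_\delta$, for large $e$. Hence the torsion submodule is $\mathcal A$-stable. Its annihilator is a nonzero $\mathcal D$-stable ideal, so it is the unit ideal.

Let $F$ be the fraction field of $R$. The algebra $\mathcal A'$ acts on $F\otimes N$. Since $\mathcal A'$ is local, every nonzero $F\#\mathcal A'$-module contains an invariant vector, and thus a copy of $F$. So $F\otimes N$ is an extension of $n=\operatorname{rank}N$ copies of $F$. As $\mathcal A'$ was arbitrary, the kernel $\mathcal I$ of $R_\delta\#\mathcal A\to\mathcal D$ satisfies $\mathcal I^nN=0$. Simplicity gives $\mathcal IN=0$. Since $\mathcal D$ is evenly graded, $N$ lies in one parity.

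Write $T_{ux}=\sum_n(u-1)^n\theta^{[n]}$. The $\theta^{[n]}$ span a copy of the algebra of locally constant functions $\mathbb Z_p\to k$, with $\theta^{[n]}$ corresponding to $\binom{\cdot}{n}$. Translate its action on $N^{2d}$ by $-d$. The resulting action commutes with $\mathcal D$, so each idempotent acts as $0$ or $1$. The action is therefore evaluation at some $w\in\mathbb Z_p$.

Now (3) follows from the identity $T_{ux'}=\sum_n(u-1)^nT_{x'}\theta^{[n]}$, which can be checked on homogeneous elements of $R_\delta$. For $r=1$, formula (3) determines the module. ∎

The next proof uses exponents of $\mathcal D$-modules in characteristic $p$, an idea of Gieseker [Gi].

**Proposition 4.2.** *Suppose $r\ge2$. If $N$ is an $R\mathcal A$-module and every $N/\ell N$ is unipotent, then $N$ is unipotent.*

*Proof.* By (U3), we may assume that $N\subset N_\delta$ and that $N_\delta$ is simple. It suffices to show that $N_\delta$ is a shift of $R_\delta$, since $N$ then contains a shift of some $\delta^nR$ with torsion quotient. Choose $w$ as in Lemma 4.1.

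*Step 1: eigenvalues along a hyperplane.* Fix $\ell$ and choose coordinates with $x_1=\ell$. Put $R'=R[(\delta/x_1)^{-1}]$ and $\Lambda=R'N$. By (U2), $\Lambda/x_1\Lambda$ has a finite filtration with factors $\Sigma^{2m}\bar R$, where $\bar R=R'/x_1$ and $m\in\mathbb Z$.

Set $x_1'=(1+\epsilon_1)x_1$ and $x'_j=x_j+\epsilon_j$ for $j\ge2$. Solve the equations $g(x_j)=x'_j$ with $g(z)=\sum_{i<r}g_iz^{p^i}$. After the first equation is divided by $x_1$, the determinant is $\delta/x_1$. So $g_i\in R'[\epsilon]$, and $g_0\equiv1+\epsilon_1\pmod{x_1}$. By (3),
$$T_{x'}v=g_0^{w+d}P_{g/g_0}v\qquad(v\text{ of degree }2d).$$
Thus $\Lambda$ is stable under $\partial_j^{[n]}$ for $j\ge2$ and under $\theta_1^{[n]}=x_1^n\partial_1^{[n]}$.

Now put $\epsilon_j=0$ for $j\ge2$, and $u=1+\epsilon_1$. Modulo $x_1$, the polynomial $g/g_0$ sends $x_j$ to $u^{-1}x_j$. So $T_{x'}$ acts on $\Sigma^{2m}\bar R$ by $u^{w+d}u^{m-d}=u^{w+m}$. In other words, $\theta_1^{[n]}$ acts by $\binom{w+m}{n}$. We call $w+m$ the *eigenvalue* on this factor.

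*Step 2: removing the singularities.* Tensor $N_\delta$ and $\Lambda$ with $\delta^{-w}$, obtaining $N'$ and $\Lambda'$. The eigenvalues on $\Lambda'/x_1\Lambda'$ are now integers. Choose $e$ larger than their absolute values.

The algebra spanned by the $\theta_1^{[n]}$ is generated by idempotents. Hence each $N'/x_1^j\Lambda'$ is a direct sum of eigenspaces with integer eigenvalues. Let $\Lambda_\ell^+\subset N'$ be the preimage of the sum of the eigenspaces with eigenvalue $\ge0$. It is independent of $j\ge e$, and
$$x_1^e\Lambda'\subset\Lambda^+_\ell\subset x_1^{-e}\Lambda'.$$
It is stable under $R$ and under the $\partial_j^{[n]}$ with $j\ge2$. It is also stable under $\partial_1^{[n]}=x_1^{-n}\theta_1^{[n]}$, which kills the eigenspaces $0,\dots,n-1$ and lowers the other eigenvalues by $n$.

The intersection $\bigcap_\ell\Lambda_\ell^+$ is therefore graded and stable under all divided derivatives. It is nonzero, since it contains $\delta^{e-w}N$ for large $e$. It is also bounded below. To see this, embed $N$ in a finite graded free $R$-module $F$. Since $R$ is factorial, the intersection lies in $\delta^{-e-w}F$ for large $e$.

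A nonzero vector of lowest degree is killed by every $\partial^{[I]}$ with $I\ne0$. By simplicity, $N'$ is a shift of $R_\delta$. So $N_\delta$ is a shift of $\delta^wR_\delta$.

*Step 3: $w$ is an integer.* Choose $j\in\mathbb Z$ with $\delta^{w+j}\in\Lambda\setminus x_1\Lambda$. The module $\Lambda/x_1\Lambda$ has rank one, so it is a shift of $\bar R$. Let $s\in\bar R$ be the nonzero image of $\delta^{w+j}$.

Each line of rational forms for $E'$ is the image of exactly $p$ lines for $E$, and $f(x_1)/x_1\equiv1\pmod{x_1}$. Therefore
$$s(x')/s(x)=(\bar\delta(x')/\bar\delta(x))^{p(w+j)},$$
where $\bar\delta$ is the determinant for $E'$. Since $r\ge2$, we may scale $x_2$ by $u$ and then set $x_2=0$. This shows that $p(w+j)$ is the order of vanishing of $s$ along $x_2=0$. Hence $w\in\mathbb Z_p\cap p^{-1}\mathbb Z=\mathbb Z$. ∎

### A vanishing range

Write $\operatorname{Ext}^{s,t}(N)=\operatorname{Ext}^s_{\mathcal A}(k,\Sigma^tN)$ and $N(n)=N\otimes_R\delta^{-n}R$. The elements of $\operatorname{Ext}^{0,-d}(N)$ are the *primitives* of degree $d$.

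We need two results of Adams, Gunawardena and Miller. The first follows from their description [AGM, §1] of $\operatorname{Ext}^{s,t}(\mathbb H)$ as a sum of groups $\operatorname{Ext}_{\mathcal A}^{s-j,t-j}(H^*(BE''),k)$, with $E''$ a quotient of $E$:
$$\operatorname{Ext}^{s,t}(\mathbb H)=0\qquad(t<s).\tag{4}$$

The second concerns the Singer construction [AGM, §2]. For an $\mathcal A$-module $F$, this is
$$\mathsf T(F)=\bigoplus_{j\in\mathbb Z,\ \varepsilon=0,1}\beta^\varepsilon P^j\otimes F,$$
with action given by the Adem formulae. Put $\mathcal A_m=\langle\beta,P^1,\dots,P^{p^{m-1}}\rangle$. As an $\mathcal A_m$-module, $\mathsf T(F)=B_m\otimes_{\mathcal A_{m-1}}F$. Here $B_m$ is a bimodule which is free over $\mathcal A_m$ on the $P^j$ with $p^m\mid j$.

**Lemma 4.3.**

(a) *$\operatorname{Ext}^{s,t}(\mathbb H(n))=0$ for $n\ge0$ and $t<s$.*

(b) *If $r=1$ and $w\in\mathbb Z_p\setminus\mathbb Z$, then $\operatorname{Ext}^{s,t}((\delta^w\mathbb H)(n))=0$ for $t-s<2n$.*

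*Proof.* (a) We prove the vanishing for $H_E^*(S^{-U})$, for every complex representation $U$, by induction on $r$ and $\dim U$. The case $U=0$ is (4). Adding a trivial character desuspends the module twice. Adding a character with kernel $E'\ne E$ enlarges the module, and the quotient is an extension of the first and second desuspensions of $H^*_{E'}(S^{-U})$. Both operations preserve the vanishing.

(b) The Adem coefficients are locally constant functions of $j\in\mathbb Z_p$. Letting $j$ range over $a+\mathbb Z$ therefore defines an exact functor $\mathsf T^a$ for each $a\in\mathbb Z_p$. Over $\mathcal A_m$, it is identified with a shift of $\mathsf T$ by replacing $a$ with a sufficiently close integer. So for $F$ free, $\mathsf T^a(F)$ is free over every $\mathcal A_m$, and hence flat over $\mathcal A$.

Moreover, $\beta^\varepsilon P^j\otimes v$ is $\mathcal A_m$-decomposable whenever $p^m\nmid j$, by the degrees of the basis of $B_m$. If $a\notin\mathbb Z$, every $j\in a+\mathbb Z$ is nonzero, so every element is decomposable. Applying $\mathsf T^a$ to a free resolution of $k$ gives $\operatorname{Tor}^{\mathcal A}(k,\mathsf T^a(k))=0$.

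The correspondence $P^j\leftrightarrow\pm yx^{(p-1)j-1}$, $\beta P^j\leftrightarrow\pm x^{(p-1)j}$ expresses $\delta^{-w}\mathbb H_\delta$ as a sum of shifts of $p-1$ such modules $\mathsf T^a(k)$. The residue pairing identifies its graded dual with a shift of $\delta^w\mathbb H_\delta$. Hence $\operatorname{Ext}(\delta^w\mathbb H_\delta)=0$.

It follows that $\operatorname{Ext}^{s,t}((\delta^w\mathbb H)(n))=\operatorname{Ext}^{s-1,t}(N'')$, where the quotient $N''=\delta^w\mathbb H_\delta/(\delta^w\mathbb H)(n)$ lies in degrees below $-2n$. The term of index $s-1$ in a minimal resolution of $k$ lies in degrees at least $s-1$. This gives the claim. ∎

The $\mathbb H_\delta\mathcal A$-module $\mathbb H_\delta$ is simple. Indeed, the Milnor primitives act as $\sum_jx_j^{p^i}\partial/\partial y_j$, so every nonzero submodule meets $R_\delta$. Its shifts are pairwise non-isomorphic by Lemma 4.3(a).

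Let $N$ be an $\mathbb H\mathcal A$-module which is unipotent, or arbitrary if $r=1$. Each composition factor of $N_\delta$ contains a simple $R_\delta\mathcal A$-module. It is therefore a shift of $\mathbb H_\delta$ or, if $r=1$, of $\delta^w\mathbb H_\delta$ with $w\notin\mathbb Z$. Call $d$ a *weight* of $N$ if $\Sigma^d\mathbb H_\delta$ is a composition factor.

**Proposition 4.4.** *Let $N$ be as above, with all weights at most $d$. For all large $n$, we have $\operatorname{Ext}^{s,t}(N(n))=0$ whenever $t-s<-d$. If $d$ is a weight, then $N(n)$ also contains a non-torsion primitive of degree $d$.*

*Proof.* We induct on $r$, the case $r=0$ being clear. The vanishing is preserved by extensions.

A torsion module is filtered by unipotent modules $N'$ over the cohomology of maximal subgroups $E'$, by (U2). For these, $N'(n)$ formed over $E$ equals $\Sigma^{-2n}N'(pn)$ formed over $E'$. By induction, their vanishing range tends to infinity with $n$.

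A torsion-free module with simple localisation contains a shift of $\delta^m\mathbb H$ or $\delta^{w+m}\mathbb H$ with torsion quotient. So Lemma 4.3 proves the first assertion.

For the second, choose $N_1\subset N_2\subset N$ such that $N_2/N_1$ is torsion-free with localisation $\Sigma^d\mathbb H_\delta$. For large $n$, the module $(N_2/N_1)(n)$ contains the primitive generator. It lifts to a primitive of $N_2(n)$ because $\operatorname{Ext}^{1,-d}(N_1(n))=0$. ∎

## 5. Detection on cyclic subgroups

For $Y\in\mathcal B(E)$, put $H_E^*Y=\pi_{-*}\operatorname{map}_{\mathbb S}(Y_{hE},k)$. This is an $\mathbb H\mathcal A$-module. Let $V=V_E$. The Thom isomorphism and the Adams tower of $\mathbb S$ give a spectral sequence
$$\operatorname{Ext}^{s,t}((H^*_EY)(n))\Longrightarrow\pi_{t-s}\operatorname{map}_E(Y,S^{nV}).\tag{5}$$
We use only two facts of obstruction theory. If the $E_2$-term vanishes for $t-s<m$, the target vanishes in degrees below $m-1$. Under the same hypothesis, every class in $E_2^{0,m}$ is realised by a map.

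**Proposition 5.1.**

(a) *If $r\ge2$ and all restrictions of $Y\in\mathcal B(E)$ to proper subgroups lie in $\mathcal P$, then $Y\in\mathcal P(E)$.*

(b) *Let $r=1$ and let $\lambda$ be a nontrivial character. Then $\mathcal B(E)$ is generated as a thick subcategory by $\mathbb S[E]$ and the $L^{w\lambda}$, $w\in\mathbb Z_p$. If $w\notin\mathbb Z$, then $(L^{w\lambda})^{tE}=0$.*

*Proof.* Put $N=H_E^*Y$. In case (a), let $\lambda$ be a character with Euler class $\ell\neq0$. The Gysin sequence embeds $N/\ell N$ in the cohomology of $Y\otimes S(\lambda)_+$. This object lies in $\mathcal P(E)$, so its cohomology is unipotent by (U1). Proposition 4.2 shows that $N$ is unipotent.

In case (b), tensoring with $L^{w\lambda}$ twists cohomology by $\delta^w$. For integers $w$ this is the Thom isomorphism, and the general case follows by continuity. So if $N_\delta\ne0$, we may twist $Y$ so that $N$ has a weight.

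We prove both generation statements by induction on the length of $N_\delta$. If $N_\delta\neq0$, let $d$ be the largest weight. Proposition 4.4 and (5) give a map $Y\to\Sigma^dS^{nV}$ realising a non-torsion primitive. On localised cohomology it induces an injection $\Sigma^d\mathbb H_\delta\to N_\delta$. Its fibre satisfies the same hypotheses and has smaller length.

If $N_\delta=0$, the cohomology of $Y\otimes Y^\vee$ is also torsion, since $k\otimes Y^\vee$ is built from trivial modules. In case (a) it is unipotent by the first paragraph. It has no weights, so Proposition 4.4 and (5) show that every map $Y\otimes Y^\vee\to S^{nV}$ is null for large $n$. Hence the Euler map $Y\to Y\otimes S^{nV}$ is null, and $Y$ is a retract of $Y\otimes S(nV)_+$. That object is built from inductions of proper restrictions of $Y$, so it lies in $\mathcal P(E)$.

Finally, for $w\notin\mathbb Z$, Lemma 4.3(b) and (5) show that the connectivity of $(L^{w\lambda}\otimes S^{nV})^{hE}$ tends to infinity. The colimit is therefore zero. ∎

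**Proof of the first assertion of Theorem B.** We may pass to a Sylow subgroup and induct on its order. So let $Q$ be a noncyclic $p$-group, and let $Y\in\mathcal B(Q)$ have all proper restrictions in $\mathcal P$. By Proposition 5.1, we may assume that the Frattini subgroup $Q_0$ is nontrivial. Put $V=V_Q$.

We claim that the genuine $Q/Q_0$-spectrum $\Phi^{Q_0}\underline Y$ is Borel complete. The argument is Carlsson's Euler class argument [Ca]; compare [Su]. For a genuine object $X$, put
$$\mathcal L(X)=\lim_n\,(S^{-nV}\otimes X)^Q.$$
Since $S^{\infty V}$ is nonequivariantly contractible, $\mathcal L(\underline Y)=0$.

Let $\mathcal G$ be the family of subgroups not containing $Q_0$. Isotropy separation gives a finite filtration of $\mathcal L(E\mathcal G_+\otimes\underline Y)$ with factors
$$\lim_n\,(S^{-nV^D}\otimes Y^{\tau D})_{h(N_Q(D)/D)},\qquad D\in\mathcal G.$$
Each $Y^{\tau D}$ is perfect. The mod $p$ Euler class of $V^D$ is nilpotent. Indeed, if $D$ is not normal, then $V^D$ has a trivial summand for $N_Q(D)$. If $D$ is normal, then $Q/D$ is not elementary abelian, and Serre's theorem on products of Bocksteins applies [Se].

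Each tower thus has pro-zero homotopy groups after tensoring with $k$. By (1), its limit is zero. Hence $\mathcal L(\widetilde E\mathcal G\otimes\underline Y)=0$. This says that $\Phi^{Q_0}\underline Y$ is complete for the family of proper subgroups of $Q/Q_0$. Its restrictions to those subgroups are compact, and hence Borel complete. The claim follows.

The group $Q/Q_0$ has rank at least two. So Proposition 5.1(a) and the claim show that $\Phi^{Q_0}\underline Y$ is compact. The same applies to $Y^\vee$ and $Y\otimes Y^\vee$. The map
$$\Phi^{Q_0}\underline Y\otimes\Phi^{Q_0}\underline{Y^\vee}\longrightarrow\Phi^{Q_0}\underline{Y\otimes Y^\vee}$$
is thus an underlying equivalence between Borel complete objects, and hence an equivalence. Taking geometric fixed points verifies the condition of Lemma 2.1 for $D=Q$. It holds for proper $D$ by hypothesis. ∎

## 6. Smith theory with exponents

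For $\alpha\in RU(Q)\otimes\mathbb Z_p$, define its *codimension function* by $D\mapsto\dim\alpha-\dim\alpha^D$.

Let $C$ be a cyclic $p$-group. Characters with the same kernel have $p$-adically equivalent spheres, by a power map. So $L^\alpha\in\mathcal B(C)$ depends only on the codimension function $a$ of $\alpha$, and we write it as $L^a$. Every function from the nontrivial subgroups of $C$ to $\mathbb Z_p$ occurs. Put
$$\Phi_aY=(Y\otimes L^{-a})^{\tau C}.$$
Changing $a$ by an integer-valued function only suspends $\Phi_aY$. The class of $a$ modulo such functions is an *exponent* of $Y$ if $\Phi_aY\ne0$. Sums over $a$ below run over representatives of these classes.

**Proposition 6.1.** *Let $Y,Y'\in\mathcal B(C)$.*

(a) *$Y$ has finitely many exponents. Each $\Phi_aY$ is perfect, with dual $\Phi_{-a}(Y^\vee)$.*

(b) *The natural map $\bigoplus_a\Phi_aY\otimes\Phi_{-a}Y'\to(Y\otimes Y')^{\tau C}$ is an equivalence.*

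(c) *An exponent of $Y$ restricts to an exponent of $Y|_D$, for every $D\le C$.*

(d) *If no restriction $Y|_D$, $D\le C$, has a nonzero exponent, then $Y\in\mathcal P(C)$.*

*Proof.* For $|C|=p$, check (a) and (b) on the generators of Proposition 5.1(b), using $\mathbb S^{tC}=\mathbb S$. Part (c) is trivial in this case.

Now let $Z<C$ have order $p$. The Tate orbit lemma [NS, Lemmas I.2.1 and II.4.1] gives $(Y_{hZ})^{t(D/Z)}=0$ for $Z\le D\le C$. Hence $(Y_{hZ})^{\tau(C/Z)}=0$, and
$$Y^{\tau C}=(Y^{hZ})^{\tau(C/Z)}\simeq(Y^{tZ})^{\tau(C/Z)},\tag{6}$$
compatibly with products. Take a faithful character $\lambda$, and put $w=a(Z)$ and $a'(D/Z)=a(D)-w$. Then (6) gives
$$\Phi_aY\simeq\Phi_{a'}\big((Y\otimes L^{-w\lambda})^{tZ}\big).$$
Parts (a), (b) and (c) follow by induction. Part (d) follows from (b) and Lemma 2.1. ∎

**Proof of the second assertion of Theorem B.** Fix $Z\le\Gamma$ of order $p$. A countably generated thick subcategory involves only countably many exponents at $Z$. But $\operatorname{Ind}_Z^\Gamma L^a$ has exponent $a$, and $\mathbb Z_p/\mathbb Z$ is uncountable. ∎

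We also need to compute fixed points of relative tensor products.

**Lemma 6.2.** *Let $K\trianglelefteq\Gamma$, and let $Y\in\mathcal B(\Gamma)$ be $Z$-perfect for every $Z\le K$ of order $p$. Then $k\otimes Y$ lies in the thick subcategory of $D^b(k\Gamma)$ generated by modules induced from subgroups meeting $K$ trivially. In particular, $Y$ is $K$-perfect.*

*Proof.* The support of an $R\mathcal A$-module $N$ is a union of subspaces belonging to subgroups of $E$. Indeed, if $N_\delta\ne0$, Lemma 4.1 shows that $N$ has full support. Otherwise, filter $N$ by modules killed by rational forms and induct on the rank.

By Quillen stratification, the support variety of $k\otimes Y$ is therefore a union of images of the varieties of elementary abelian subgroups. By hypothesis, these subgroups meet $K$ trivially. The result follows because thick tensor ideals of the stable module category are classified by their supports [BCR, BIK]. ∎

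**Proposition 6.3.** *Let $\Gamma\to C$ be a surjection onto a cyclic $p$-group, with kernel $K$. If $Y\in\mathcal B(\Gamma)$ is $K$-perfect, the natural map*
$$(Y^{hK})^{\tau C}\longrightarrow\bigoplus_{[\sigma]}(Y^{\tau\sigma(C)})^{hC_K(\sigma)}$$
*is an equivalence. The sum runs over $K$-conjugacy classes of sections $\sigma:C\to\Gamma$.*

*Proof.* Suppose first that $|C|=p$. Both sides are exact in $Y$. By (1) and the norm sequence, each side is the limit of its values on the $Y\otimes\mathbb S_m$. So it suffices to treat $k\otimes Y$, and by Lemma 6.2 to treat modules $\operatorname{Ind}_D^\Gamma U$ with $D\cap K=1$.

If $D=1$, both sides vanish. If $D=\sigma(C)$, the left side is $U^{tD}$. By the Mackey formula, only $[\sigma]$ contributes on the right, and $(\operatorname{Ind}_D^\Gamma U)^{tD}$ is the $C_K(\sigma)$-object induced from $U^{tD}$. The map is then the identity of $U^{tD}$.

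In general, let $Z\le C$ have order $p$. Apply the case just proved to the preimage of $Z$, and then apply $(-)^{\tau(C/Z)}$, using (6). Classes of sections $\sigma_1$ over $Z$ which are not fixed by $C/Z$ give properly induced objects, and these contribute zero. A fixed class gives a surjection
$$\Gamma'=C_\Gamma(\sigma_1)/\sigma_1(Z)\longrightarrow C/Z$$
with kernel $K'=C_K(\sigma_1)$, together with an object $Y'=Y^{t\sigma_1(Z)}\in\mathcal B(\Gamma')$.

This object is $K'$-perfect. To see this, let $Z'\le K'$ have order $p$. The first case, applied to $Z'\times\sigma_1(Z)$, makes $(Y')^{hZ'}$ a summand of the perfect module $(Y^{hZ'})^{t\sigma_1(Z)}$. Also $(Y')^{tZ'}$ is perfect by Proposition 6.1. Hence $Y'_{hZ'}$ is perfect, which forces $Y'$ to be $Z'$-perfect. Now apply Lemma 6.2.

Sections of $\Gamma'\to C/Z$ correspond to sections of $\Gamma\to C$ extending $\sigma_1$, and corresponding sections have the same centraliser in $K'$. Induction on $|C|$ finishes the proof. ∎

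## 7. Every equivalence over the sphere has splendid reduction

We prove $1\Rightarrow3$ in Theorem A. Let $M$ be an invertible $(\mathbb S[G]b,\mathbb S[H]c)$-bimodule.

Choose a defect group $P$ of $b$ and a source idempotent $i\in(kGb)^P$. We use the following standard facts [L2, Chapters 6 and 8].

* For $Q\le P$, the idempotent $\operatorname{Br}_Q(i)$ is nonzero and lies in a single block $e_Q$ of $kC_G(Q)$.
* The conjugation maps between subgroups of $P$ which preserve these blocks form the fusion system $\mathcal F$.
* Multiplication $kGi\otimes_PikG\to kGb$ is a split surjection of bimodules.

Lift $i$ to an idempotent $\tilde i\in\pi_0(\mathbb S[G]b)^{hP}$, as in Section 3. It splits off a summand $I\in\mathcal P(P\times G)$ of $\mathbb S[G]b$ with reduction $ikG$. Put
$$U=I\otimes_GM\in\mathcal B(P\times H).$$

### Step 1: the exponents of $U$

Let $C\le P$ be cyclic and put $K=C_G(C)$. For a homomorphism $\chi:C\to H$, let $M_\chi$ and $U_\chi$ denote the restrictions to the graph of $\chi$. Then $\Phi_aM_\chi$ carries an action of $K\times C_H(\chi)$.

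Apply Propositions 6.3 and 6.1 to $\mathbb S[G]b\simeq(M\otimes M^\vee)^{hH}$. By naturality, we get a $K\times K$-equivariant decomposition
$$(\mathbb S[G]b)^{\tau C}\simeq\bigoplus_{[\chi],\,a}\operatorname{End}_{C_H(\chi)}(\Phi_aM_\chi),\tag{7}$$
where $C$ acts on the left side by conjugation.

Multiply (7) on both sides by the block $e_C$. The left side then has reduction $kKe_C$, which is an indecomposable bimodule. So exactly one summand survives on the right. That is, exactly one pair $([\chi],a)$ satisfies $e_C\Phi_aM_\chi\ne0$. Call its second component $a_C$.

The idempotent $\tilde i$ acts on $\Phi_aM_\chi$ through its image in $\pi_0\mathbb S[G]^{\tau C}=WK$. This image lifts $\operatorname{Br}_C(i)$, so it lies in the block $e_C$. Thus $\Phi_aU_\chi$ is a retract of $e_C\Phi_aM_\chi$, and $a_C$ is the only possible exponent of any $U_\chi$.

Some $U_\chi$ does have this exponent. Otherwise the analogue of (7) for $I\simeq(U\otimes M^\vee)^{hH}$ would give $I^{\tau C}=0$, contradicting $\operatorname{Br}_C(i)\ne0$. By Proposition 6.1(c), $a_C$ therefore restricts to $a_D$ for $D\le C$. So the $a_C$ are the restrictions of a single function
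$$a:\{\text{nontrivial cyclic subgroups of }P\}\longrightarrow\mathbb Z_p/\mathbb Z.$$
The definition of $a_C$ uses only the pair $(C,e_C)$ and is invariant under conjugation in $G$. Hence $a$ is $\mathcal F$-invariant.

### Step 2: cancelling the exponents

Consider $\mathcal F$-stable functions $\theta:P\to\mathbb Q$ for which $\theta(u)$ depends only on $\langle u\rangle$. By triangularity, the assignment
$$\theta\longmapsto\Big(C\mapsto|C|^{-1}\sum_{u\in C}\theta(u)\Big)$$
identifies them with the $\mathcal F$-invariant rational-valued functions on cyclic subgroups. By Artin induction, each $\theta$ has a nonzero multiple which is a virtual character. So the codimension functions of $\mathcal F$-stable virtual representations have finite index among the $\mathcal F$-invariant integer-valued functions on nontrivial cyclic subgroups.

The group $\mathbb Z_p/\mathbb Z$ is divisible. Hence there is an $\mathcal F$-stable $\alpha\in RU(P)\otimes\mathbb Z_p$ whose codimension function on cyclic subgroups is congruent to $-a$.

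Inflate $L^\alpha$ to $P\times H$, and let $D\le P\times H$ be a cyclic $p$-subgroup. If $D\cap H=1$, then $D$ is a graph, and $L^\alpha\otimes U$ has no nonzero exponent on $D$ by Step 1. If $D\cap H\ne1$, it has no exponents on $D$ at all, by $H$-perfectness and Proposition 6.1(c). Proposition 6.1(d) and Theorem B give
$$L^\alpha\otimes U\in\mathcal P(P\times H).\tag{8}$$

### Step 3: an autoequivalence which is trivial over $W$

Put $Y=\operatorname{Ind}_{\Delta P}^{G\times G}L^\alpha$. Its reduction is the permutation module $kG\otimes_PkG$ on $\Omega=G\times_PG$.

Let $s:kGb\to kGi\otimes_PikG$ be a bimodule splitting of multiplication. The map $\varepsilon(g\otimes g')=s(gig')$ is an idempotent endomorphism of $k[\Omega]$ with image isomorphic to $kGb$. We claim that $\varepsilon$ lifts to an endomorphism of $Y$.

The map $\varepsilon$ is determined by
$$\xi=\varepsilon(1\otimes1)\in(A\otimes_PA)^P,\qquad A=ikGi.$$
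Write $\xi$ as a combination of sums over $P$-orbits in $\Omega$. Suppose that the orbit of $[g,g']$ occurs, and let $Q\le P$ be the stabiliser of this point. Then $\varphi(u)=g^{-1}ug=g'ug'^{-1}$ defines an injection $\varphi:Q\to P$.

The Brauer quotient of a tensor product over $P$ decomposes naturally according to the $P$-conjugacy classes of such injections [BD]. The $\varphi$-component of $\operatorname{Br}_Q(\xi)$ is nonzero. So the Brauer quotient of $A$ at the graph of $\varphi$ is nonzero. That quotient is
$$\operatorname{Br}_Q(i)\,kC_G(Q)\,g\operatorname{Br}_{\varphi(Q)}(i).$$
Hence $e_Q=ge_{\varphi(Q)}g^{-1}$, and $\varphi$ belongs to $\mathcal F$.

The endomorphism defined by this orbit is the composite of transfer to $\Delta Q$, conjugation to $\Delta\varphi(Q)$, and projection. Since $\alpha$ is $\mathcal F$-stable, there is an equivalence $L^\alpha|_Q\simeq\varphi^*L^\alpha$, which we normalise to have degree one. With this equivalence, the same composite defines an endomorphism of $Y$. Taking a $W$-linear combination gives a lift $\tilde\varepsilon$ of $\varepsilon$, as claimed.

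Let $T$ be the $p$-completed mapping telescope of $\tilde\varepsilon$. On each homotopy group of $Y$, Fitting's lemma splits $\tilde\varepsilon$ into an automorphism and a topologically nilpotent endomorphism. Therefore the composite $\lim_{\tilde\varepsilon}Y\to Y\to T$ is an equivalence. So $T$ is a summand of $Y$ whose reduction is the image of $\varepsilon$. Now $W\otimes T$ is a $p$-permutation lift of $kGb$, and such lifts are unique. Hence
$$W\otimes T\simeq WGb.$$

By the projection formula, $Y$ has the summand
$$Y_1=\operatorname{Ind}_{P\times G}^{G\times G}(L^\alpha\otimes I).$$
Its reduction $kG\otimes_PikG$ contains the image of $\varepsilon$. The composite $T\to Y_1\to T$ is thus an equivalence modulo $p$, and hence an equivalence. So $T$ is a retract of $Y_1$.

### Step 4: the splendid complex

Put $X=T\otimes_GM$. It is a retract of
$$Y_1\otimes_GM=\operatorname{Ind}_{P\times H}^{G\times H}(L^\alpha\otimes U),$$
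so $X\in\mathcal P(G\times H)$ by (8). Also $W\otimes X\simeq W\otimes M$, so $X$ is invertible.

It remains to see that only twisted diagonal orbits are needed to build $X$. Restrict to a Sylow $p$-subgroup of $G\times H$, where $\underline X$ is compact. A subgroup $Q$ which is not twisted diagonal has a central subgroup $Z$ of order $p$ lying in $G$ or in $H$. The compact $Q/Z$-spectrum $\Phi^Z\underline X$ has underlying spectrum $X^{tZ}=0$. Being Borel complete, it is zero. Hence $X^{\tau Q}=0$.

It follows that $\underline X\simeq E\mathcal G_+\otimes\underline X$, where $\mathcal G$ is the family of twisted diagonal subgroups. By compactness and transfer, $X$ lies in the thick closure of $\mathcal H(G,H)$.

Apply the weight complex functor $\omega$ to the equivalences $X\otimes_HX^\vee\simeq\mathbb S[G]b$ and $X^\vee\otimes_GX\simeq\mathbb S[H]c$. This shows that $\mathcal O\otimes\omega(X)$ is a splendid Rickard complex. It represents $\mathcal O\otimes X\simeq\mathcal O\otimes M$, which completes the proof of Theorem A. ∎

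## References

[AGM] J. F. Adams, J. H. Gunawardena, H. Miller, *The Segal conjecture for elementary abelian $p$-groups*, Topology 24 (1985).

[Ao] K. Aoki, *The weight complex functor is symmetric monoidal*, Adv. Math. 368 (2020).

[BCR] D. Benson, J. Carlson, J. Rickard, *Thick subcategories of the stable module category*, Fund. Math. 153 (1997).

[BIK] D. Benson, S. Iyengar, H. Krause, *Stratifying modular representations of finite groups*, Ann. of Math. 174 (2011).

[BD] R. Boltje, S. Danz, *A ghost ring for the left-free double Burnside ring and an application to fusion systems*, Adv. Math. 229 (2012).

[BP] R. Boltje, P. Perepelitsky, *$p$-permutation equivalences between blocks of group algebras*, J. Algebra 664 (2025).

[Ca] G. Carlsson, *Equivariant stable homotopy and Segal's Burnside ring conjecture*, Ann. of Math. 120 (1984).

[CR] J. Chuang, R. Rouquier, *Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification*, Ann. of Math. 167 (2008).

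[FTY] T. Feng, D. Treumann, A. Yuan, *$G$-spectra of cyclic defect*, arXiv:2301.03184.

[Gi] D. Gieseker, *Flat vector bundles and the fundamental group in non-zero characteristics*, Ann. Scuola Norm. Sup. Pisa 2 (1975).

[Hu] X. Huang, *Morita equivalent blocks with an endotrivial source that are not globally isotypic*, arXiv:2608.31083.

[KK] S. Koshitani, N. Kunugi, *Broué's conjecture holds for principal 3-blocks with elementary abelian defect group of order 9*, J. Algebra 248 (2002).

[L1] M. Linckelmann, *On equivalences for cohomological Mackey functors*, arXiv:1510.01627.

[L2] M. Linckelmann, *The Block Theory of Finite Group Algebras*, vol. II, Cambridge University Press, 2018.

[Lu] J. Lurie, *Higher Algebra*, §7.4.1, and *Spectral Algebraic Geometry*, §16.2.

[NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).

[Ri] J. Rickard, *Splendid equivalences: derived categories and permutation modules*, Proc. London Math. Soc. 72 (1996).

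[R1] B. Rognerud, *Equivalences between blocks of $p$-local Mackey algebras*, arXiv:1305.0344.

[R2] B. Rognerud, *Equivalences between blocks of cohomological Mackey algebras*, arXiv:1406.6241.

[Se] J.-P. Serre, *Sur la dimension cohomologique des groupes profinis*, Topology 3 (1965).

[So] V. Sosnilo, *Theorem of the heart in negative $K$-theory for weight structures*, Doc. Math. 24 (2019).

[Su] V. Subramanian, *The Segal conjecture for large objects and semiadditive lifts*, arXiv:2610.40209.

[TW] J. Thévenaz, P. Webb, *The structure of Mackey functors*, Trans. Amer. Math. Soc. 347 (1995).
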